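\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\ep}{\epsilon}
\newcommand{\hIG}{h^{\mathrm{IG}}}
\newcommand{\hc}{h^{\mathrm{cone}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\mesh}{mesh}
\DeclareMathOperator{\En}{Energy}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Osc}{Osc}

\title{The conformal factor of the mated-CRT map\\ converges to the Liouville field}
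\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A triangulation becomes a Riemann surface when each face is taken to be a unit equilateral triangle. In a uniformizing coordinate its metric is $e^{2u}|dz|^2$, and $-\Delta u$ is its discrete curvature, which has mass $\frac\pi3(6-\deg v)$ at each vertex $v$. We prove that for the mated-CRT map with any parameter $\gamma\in(0,2)$, the function $u$ converges in probability to $h/Q$, as a distribution modulo constants. Here $h$ is the field of the limiting Liouville quantum gravity surface and $Q=2/\gamma+\gamma/2$. Consequently the discrete curvature converges, with no normalization, to $-\Delta h/Q$.

For these maps and this embedding, this settles a conjecture of Contreras Hip and Gwynne on the scaling limit of discrete curvature. The constant is not the value $\gamma/2$ suggested by the formal metric $e^{\gamma h}|dz|^2$. It is the one in the David--Distler--Kawai description of the conformal factor. The proof starts from the finite energy method of Gwynne, Miller and Sheffield, which treats environments modulo scaling. It then recovers the local length scale by a contraction argument and a renewal equation.
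\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Basic definitions}

This paper shows that the curvature of certain random triangulations has a scaling limit, and identifies the limit. We begin by introducing the three objects in the statement: the conformal factor of a triangulation, the mated-CRT map, and the Liouville field. A reader who knows them can go directly to Section~\ref{sec-overview}.

\begin{defn}
A \emph{triangulation} is a locally finite planar map with triangular faces (multiple edges allowed) whose underlying oriented surface $\Sigma$ is homeomorphic to the plane. We make each face a unit equilateral triangle. This gives $\Sigma$ a metric and the structure of a Riemann surface. If $F$ is injective and holomorphic on an open subset of $\Sigma$, the image of the metric under $F$ has the form $e^{2u_F}|dz|^2$. We call $u_F$ the (logarithmic) \emph{conformal factor}.
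\end{defn}

The metric is flat away from the vertices and has cone angle $\frac\pi3\deg v$ at $v$. Hence, as distributions,
\begin{equation}\label{eq-curv}
-\Delta u_F=\sum_v\frac\pi3(6-\deg v)\,\delta_{F(v)} .
\end{equation}
The right side is the \emph{discrete curvature}. If $\psi$ is a conformal map, then
\begin{equation}\label{eq-change}
u_F=u_{\psi\circ F}\circ\psi+\log|\psi'| .
\end{equation}

\begin{defn}\label{def-mated}
Let $\gamma\in(0,2)$ and let $(L,R)$ be a pair of two-sided Brownian motions with correlation $-\cos(\pi\gamma^2/4)$. For $\ep>0$, let $\cT^\ep\subset\R$ be independent of $(L,R)$ and of one of two types.
\begin{itemize}
\item \textbf{Regular:} $\cT^\ep=\ep(\mathbb Z+\theta)$, with $\theta$ uniform on $[0,1]$.
\item \textbf{Poisson:} $\cT^\ep$ is a Poisson process of intensity $1/\ep$.
\end{itemize}
The vertices of the \emph{mated-CRT map} $\Sigma^\ep$ are the closed intervals between successive points of $\cT^\ep$. Consecutive intervals are joined by an edge. Two non-consecutive intervals $I,J$ are joined by an \emph{$L$-edge} if $\max(\inf_IL,\inf_JL)$ is at most the infimum of $L$ over the gap between them. We define $R$-edges in the same way. Drawing the $L$-edges above the real line and the $R$-edges below it makes $\Sigma^\ep$ a triangulation.
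\end{defn}

Set
\[
Q:=\frac2\gamma+\frac\gamma2 .
\]
For a Gaussian free field (GFF) $h$ or a variant of it, $h_r(z)$ denotes the average of $h$ on $\partial B_r(z)$. The Liouville quantum gravity (LQG) measure is $\mu_h=\lim_{r\to0}r^{\gamma^2/2}e^{\gamma h_r(z)}dz$. It is preserved by the change of coordinates $h\mapsto h\circ\psi+Q\log|\psi'|$ \cite{DS}.

Let $\hc$ be a $\gamma$-quantum cone in its circle average embedding. Let $\eta$ be an independent whole-plane space-filling SLE$_{16/\gamma^2}$, parameterized by $\mu_{\hc}$ with $\eta(0)=0$. By the mating of trees theorem \cite{DMS,GHMS}, the left and right boundary length processes of $\eta$ have the law of $(L,R)$, up to a constant factor. We always build $\Sigma^\ep$ from these processes, with $\cT^\ep$ independent of $(\hc,\eta)$. The set $\eta(I)$ is the \emph{cell} of the vertex $I$. The facts we need about these objects are listed in Section~\ref{sec-facts}.

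\subsection{Overview of results}\label{sec-overview}

Polyakov's approach to random surfaces \cite{Pol} writes the metric as $e^{2u}|dz|^2$ and describes the law of $u$. In the form due to David \cite{Dav} and Distler and Kawai \cite{DK}, the Gaussian part of this law has formal density
\begin{equation}\label{eq-ddk}
\exp\Big(-\frac{25-\mathbf c}{24\pi}\int|\nabla u|^2\Big),
\end{equation}
where $\mathbf c=25-6Q^2$ is the matter central charge. A random triangulation has an actual conformal factor, and one can ask whether this function converges to such a field. By \eqref{eq-curv}, this is a question about discrete curvature.

Contreras Hip and Gwynne \cite{CG} defined the Gaussian curvature of an LQG surface in terms of $\Delta h$, and conjectured that it is the scaling limit of the discrete curvature of random planar maps. They considered mated-CRT maps with the vertices placed in their cells. They proved that the curvature integrated against a $C^2$ test function is of order $\ep^{o(1)}$, whereas the total curvature of a segment of $\eta$ is of order $\ep^{-1/4}$. To our knowledge, neither tightness nor convergence for smooth test functions has been proved for any random planar map.

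Much more is known about the positions of the vertices. Mated-CRT maps converge to LQG under the Tutte embedding \cite{GMS-tutte}, the Smith embedding \cite{BGS}, and circle packing and Riemann uniformization \cite{HY-mated}. There are now corresponding results for tree-weighted maps \cite{Hol,HY-tree}. Results of this kind give the limit of the area measure $e^{2u}dz$, but they do not determine the limit of $u$. The curvature consists of about $1/\ep$ atoms of order one and of both signs. Knowing their positions up to $o(1)$, or up to a small power of $\ep$, does not control their sum against a test function.

We prove convergence of the conformal factor and of the curvature for mated-CRT maps under Riemann uniformization (Theorem~\ref{thm-main}). This follows from a statement about general triangulations built locally from a GFF (Theorem~\ref{thm-general}). We do not treat other embeddings, or combinatorial models such as uniform triangulations. The conjecture remains open for those.

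Our starting point is the main idea of Gwynne, Miller and Sheffield \cite{GMS}. In two dimensions the Dirichlet energy per unit area does not depend on the local length scale. One can therefore average it over Lebesgue-typical points of an environment with no typical length scale, and its finiteness forces a given embedding to be close to the canonical one. In \cite{GMS} the local length scale is factored out. Here its logarithm is the quantity we want to find.

\subsection{The conformal factor of the mated-CRT map}

Let $\phi^\ep:\Sigma^\ep\to\C$ be a uniformizing map. We normalize it to send the vertices whose cells contain $0$ and $1$ to $0$ and $1$. (These vertices are distinct with probability tending to one. If they coincide, the normalization is arbitrary.) Write $u^\ep=u_{\phi^\ep}$.

\begin{thm}\label{thm-main}
Let $\gamma\in(0,2)$ and let $\cT^\ep$ be regular or Poisson. For each $f\in C_c^\infty(\C)$ with $\int f=0$,
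\begin{equation}\label{eq-main-u}
\int u^\ep f\,dz\longrightarrow\frac1Q(\hc,f)\quad\text{in probability as }\ep\to0 .
\end{equation}
Consequently, for each $f\in C_c^\infty(\C)$,
\begin{equation}\label{eq-main-K}
\sum_v\frac\pi3(6-\deg v)f(\phi^\ep(v))\longrightarrow-\frac1Q(\hc,\Delta f)\quad\text{in probability}.
\end{equation}
\end{thm}

The GFF has formal density $\exp(-\frac1{4\pi}\int|\nabla h|^2)$, so $h/Q$ has formal density \eqref{eq-ddk}. In the unit disk $\D$, the field $\hc$ is a GFF minus $\gamma\log|\cdot|$. The limit \eqref{eq-main-K} therefore gives a central limit theorem for vertex degrees, with no normalizing factor.

\begin{cor}
For $f\in C_c^\infty(\D)$, the sum $\sum_v(6-\deg v)f(\phi^\ep(v))$ converges in law to a Gaussian with
\[
\text{mean }\ \frac{6\gamma}Qf(0)\qquad\text{and variance }\ \frac{108}{\pi(25-\mathbf c)}\int|\nabla f|^2 .
\]
\end{cor}

\subsection{Triangulations built locally from a free field}\label{sec-general}

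We now state the general result. It involves no SLE, and $Q$ can be any positive number. We write $B_r=B_r(0)$.

\begin{defn}\label{def-embedded}
An \emph{embedded triangulation} consists of a triangulation $\Sigma$, a continuous map $g:\Sigma\to\C$ which is affine on each triangle, and a compact set $H_T$ for each triangle $T$. We require that:
\begin{itemize}
\item $H_T$ contains the images of the vertices of $T$, and the sets $H_T$ form a locally finite cover of $\C$;
\item there is an orientation-preserving homeomorphism $\Xi:\Sigma\to\C$ with $|\Xi-g|\le2\diam H_T$ on each $T$.
\end{itemize}
For $U\subset\C$, let $\mesh(U)$ be the largest diameter of a set $H_T$ which meets $U$.
\end{defn}

\begin{defn}
Suppose $\mesh(B_{0.9r}(z))\le10^{-3}r$. The \emph{patch} $\cS(z,r)$ is the union of the triangles $T$ for which $H_T$ meets $B_{0.9r}(z)$. It is viewed as an abstract oriented complex together with the map $(g-z)/r$, which we again call $g$. If the mesh is larger, the patch is empty. For a non-empty patch $\cS$ set
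\begin{gather*}
\cS^\circ:=\{x\in\cS:|g(x)|<0.8\},\qquad\En(\cS):=\int_\cS|\nabla g|^2,\\
Z(\cS):=\log(2+\#\{\text{triangles of }\cS\})+\max\{\deg v:v\in\cS,\ |g(v)|<0.85\}.
\end{gather*}
For the empty patch, $\En=Z=0$. A \emph{$\delta$-chart} of a non-empty patch is a holomorphic function $F$ on $\cS^\circ$ with $\sup|F-g|<\delta$.
\end{defn}

When $\delta\le1/100$, a $\delta$-chart has a conformal factor $u_F$ on $B_{3/4}$ (Lemma~\ref{lem-chart}).

Let $h$ be the restriction to $\D$ of a whole-plane GFF with $h_1(0)=0$. Its covariance is $-\log|z-w|$. Let $\hIG$ be an independent whole-plane GFF modulo $2\pi\chi$, for some $\chi>0$, so its additive constant is uniform. Let $\Sigma_t$, $t\in\R$, be a measurable family of random embedded triangulations on the same probability space. We think of $\Sigma_t$ as built from $(h+t,\hIG)$. Its patches are denoted by $\cS_t(z,r)$, and $\cS_t:=\cS_t(0,1)$.

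For $B_r(z)\subset\D$, define the \emph{level} and the \emph{rescaled fields} by
\[
\tau_t(z,r):=t+h_r(z)+Q\log r,\qquad
\omega_t(z,r):=\big(h(z+r\,\cdot)+t+Q\log r,\ \hIG(z+r\,\cdot)\big)\big|_\D .
\]
The formula for the covariance shows that, with $\lambda=\log(1/r)$,
\begin{equation}\label{eq-zoom}
\tau_t(z,r)\sim N(t-Q\lambda,\lambda),\qquad
\omega_t(z,r)\overset d=(h+\tau,\hIG)|_\D\ \text{ given }\tau_t(z,r)=\tau .
\end{equation}
We assume that the following hold for some $C,c>0$ and $p>1$.
\begin{enumerate}
\item\label{hyp-local}\textbf{Locality.} There is a probability kernel $\cK$ from pairs of fields on $\D$ to patches with the following properties. Take one disk, or two disjoint disks, $B_r(z_i)\subset\D$. Replace the patches $\cS_t(z_i,r)$ by conditionally independent samples from $\cK(\omega_t(z_i,r),\cdot)$. Then the joint law of the levels and the patches changes by at most $C\,\E[e^{-c\tau_t(z_1,r)_+}]$ in total variation. Moreover, for each $\tau$ the law $\mathbf P_\tau$ of a sample from $\cK((h+\tau,\hIG),\cdot)$ is invariant under rotations of $g$.
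\item\label{hyp-mesh}\textbf{Small triangles.} For $t\ge0$, the triangulation $\Sigma_t$ satisfies $\P[\mesh(B_{0.95})>e^{-ct}]\le Ce^{-ct}$.
\item\label{hyp-moment}\textbf{Moments.} Let $B_r(z)\subset\D$. Given $\tau_t(z,r)=\tau$, the patch $\cS_t(z,r)$ satisfies
\[
\E[\En]\le C,\qquad\|\En\|_p\le C(1+\tau_+),\qquad\|Z\|_4\le C(1+\tau_+).
\]
\end{enumerate}
The first bound in hypothesis~\ref{hyp-moment} plays the role of the finite specific energy condition of \cite{GMS}.

\begin{thm}\label{thm-general}
Assume these three hypotheses.
\begin{enumerate}
\item[(i)] For each $\delta>0$ there are $C,c>0$ such that $\P[\cS_t\text{ has no $\delta$-chart}]\le Ce^{-ct}$ for $t\ge0$.
\item[(ii)] Let $F_t$ be holomorphic on $\cS_t^\circ$, with $\sup|F_t-g|\to0$ in probability as $t\to\infty$. Then
\[
\sup\Big\{|(u_{F_t}-h/Q,f)|:f\in C_c^\infty(B_{1/2}),\ \textstyle\int f=0,\ \|f\|_{C^2}\le1\Big\}\to0\quad\text{in probability}.
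\]
\end{enumerate}
\end{thm}

\subsection{Why the constant is $1/Q$}

This subsection is heuristic and is not used later. The metric $e^{\gamma h}|dz|^2$ formally has conformal factor $\gamma h/2$. However, $u$ changes by $\log|\psi'|$ under a conformal map, while $h$ changes by $Q\log|\psi'|$. So $h/Q$ is the only multiple of $h$ which transforms like a conformal factor.

The same constant appears when one follows a Lebesgue-typical point $z$, as in \cite{DS}. The mass of $B_r(z)$ is roughly $r^{\gamma Q}e^{\gamma h_r(z)}$. The triangle at $z$ has the diameter $r$ at which this mass equals $\ep$. Thus
\[
u(z)\approx-\log r\approx\frac{h_r(z)}Q+\frac{\log(1/\ep)}{\gamma Q}.
\]
This is consistent with the convergence of $\ep e^{2u}dz$ to a multiple of $\mu_h$, because $\mu_h$ gives no mass to Lebesgue-typical points.

The difficulty is that about $\log(1/\ep)$ scales separate a triangle from the macroscopic scale. The uniformizing map differs slightly from the given embedding at each of them, and we need $u$ up to an error $o(1)$.

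\subsection{Outline}

\textbf{Section~\ref{sec-charts}} proves Theorem~\ref{thm-general}(i). We first prove a law of large numbers for patches. The energy bound then shows that limits of uniformizing maps are quasiconformal, and rotation invariance shows that they are conformal. This use of rotation invariance is familiar from the homogenization of random quasiconformal maps \cite{IM,ARST}. For mated-CRT maps, convergence of the uniformizing maps is due to Holden and Yu \cite{HY-mated}. We include a proof because we need an exponential bound on the probability of failure.

\medskip\noindent
\textbf{Section~\ref{sec-conv}} contains the main argument. We compare the average of $u$ over a patch with its averages over smaller patches. The mean of this average satisfies an approximate renewal equation, and its fluctuations contract. Each error is a small multiple of the oscillation of $u$, which is in turn controlled by the averages. These inequalities close without any rate of convergence for the uniformizing map. The scheme is in the spirit of the renormalization of additive quantities by Armstrong, Kuusi and Mourrat \cite{AKM}.

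\medskip\noindent
\textbf{Section~\ref{sec-mated}} checks the hypotheses for mated-CRT maps and proves Theorem~\ref{thm-main}.

\subsection*{Basic notation}

We write $(u,f)$ for the pairing of a distribution with a test function and $|U|$ for the area of $U$. The $L^p$ norm of a random variable is $\|\cdot\|_p$, and $x_+=\max(x,0)$. If $X$ is a function on patches and $t$ is understood, then $X(z,r):=X(\cS_t(z,r))$. Positive constants $C,c$ may change from line to line. All random choices are made measurably.

\section{Existence of almost flat charts}\label{sec-charts}

In this section and the next we assume the hypotheses of Section~\ref{sec-general}. Section~\ref{sec-avg} contains the averaging estimates and Section~\ref{sec-compact} contains two deterministic lemmas. We combine them in Section~\ref{sec-flat}.

\subsection{Averages over small patches}\label{sec-avg}

The next lemma takes the place of the ergodic theorem of \cite{GMS}. In Section~\ref{sec-conv} it will matter that the main error term is proportional to a standard deviation.

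\begin{lem}\label{lem-avg}
There are $a,c,C>0$ such that the following holds. Let $X$ be a complex function on patches with $|X|\le1+Z$. Let $x(t)$ and $v(t)$ be the mean and standard deviation of $X(\cS_t)$. Let $t\ge0$ and $e^{-t/(4Q)}\le r\le1/100$. For $z\in B_{0.92}$ put $Y(z)=X(z,r)-x(\tau_t(z,r))$, and let $\tau$ have the law of $\tau_t(z,r)$. Then
\begin{equation}\label{eq-one}
|\E Y(z)|\le Ce^{-ct},\qquad\|Y(z)\|_2\le\|v(\tau)\|_2+Ce^{-ct}.
\end{equation}
For each deterministic $w$ with $|w|\le1$,
\begin{equation}\label{eq-two}
\Big\|\int_{B_{0.92}}w(z)Y(z)\,dz\Big\|_2\le Cr^a\|v(\tau)\|_2+Ce^{-ct}.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $|X|\le1$. Let $\tilde x(\tau)$ and $\tilde v(\tau)$ be the mean and standard deviation of $X$ under $\mathbf P_\tau$. Define $\tilde Y$ in the same way as $Y$, using $\tilde x$ and patches sampled from $\cK$. By \eqref{eq-zoom}, $\tilde Y(z)$ has conditional mean zero given $\tau_t(z,r)$, and $\|\tilde Y(z)\|_2=\|\tilde v(\tau)\|_2$.

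Let $|z-z'|>2r$ and $r'=\min(|z-z'|/2,1/20)$. With $2a=\min(1,1/(2\chi^2))$, we claim that
\begin{equation}\label{eq-cov}
\big|\E[\tilde Y(z)\overline{\tilde Y(z')}]\big|\le(r/r')^{2a}\|\tilde v(\tau)\|_2^2 .
\end{equation}
The two samples are conditionally independent, so we may replace $\tilde Y(z)$ and $\tilde Y(z')$ by their conditional expectations given the fields.

We use two facts about the maximal correlation of a pair of $\sigma$-algebras. For jointly Gaussian families it equals the maximal correlation of linear functionals \cite{KR}. For a product of independent pairs it is the largest of the individual maximal correlations \cite{Wit}.

Expand a whole-plane GFF in Fourier series on the circles around $z$. As functions of the logarithm of the radius, the modes are independent. The zero mode is a Brownian motion, and the $n$th mode is a stationary Ornstein--Uhlenbeck process of rate $|n|$. For $\hIG$, the zero mode is a stationary Brownian motion on a circle of length $2\pi\chi$, which has spectral gap $1/(2\chi^2)$. So the restrictions of $\hIG$ to $B_r(z)$ and to $\C\setminus B_{r'}(z)$ have maximal correlation at most $(r/r')^{2a}$.

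For $h$, let $\mathcal H$ be the Gaussian space generated by $(h-h_r(z))|_{B_r(z)}$. Let $\mathcal H'$ be generated by the increments of the zero mode outside radius $r$ and by the other modes outside radius $r'$. The correlation between $\mathcal H$ and $\mathcal H'$ is at most $r/r'$. Since $B_{r'}(z)\subset\D$, the space $\mathcal H'$ contains $h_r(z)$ and the linear functionals of $h|_{B_r(z')}$. Also $h_r(z)$ is orthogonal to $\mathcal H$. Hence the correlation bound persists after conditioning on $h_r(z)$. Under this conditioning $\tilde Y(z)$ is centered, and \eqref{eq-cov} follows from the Cauchy--Schwarz inequality.

Integrating \eqref{eq-cov}, and using Cauchy--Schwarz when $|z-z'|\le2r$, proves the lemma for $\tilde Y$ and $\tilde v$. The lower bound on $r$ gives
\begin{equation}\label{eq-level}
\P[\tau<t/2]\le e^{-ct}.
\end{equation}
Hypothesis~\ref{hyp-local} for the disk $\D$ shows that $|x-\tilde x|+|v-\tilde v|\le Ce^{-c\tau_+}$ at level $\tau$. The same hypothesis for the small disks then shows that the first and second moments of $Y$ and $\tilde Y$ used above differ by at most $Ce^{-ct}$. This proves the lemma when $|X|\le1$.

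In general, apply this case to $M^{-1}X1_{|X|\le M}$. By hypothesis~\ref{hyp-moment}, the remainder $X1_{|X|>M}$ contributes at most $C(1+t)^2/M$ to each quantity in the statement. Take $M=e^{ct/2}$ and decrease $c$.
\end{proof}

\begin{lem}\label{lem-lln}
There are $\beta,\Lambda>0$ such that, with $r_t=e^{-\beta t}$, each of the following events fails with probability exponentially small in $t$.
\begin{enumerate}
\item[(a)] $\mesh(B_{0.95})\le10^{-3}r_t$.
\item[(b)] $\int_UX(z,r_t)\,dz\le\ell|U|+\zeta$. Here $U\subset B_{0.92}$ and $\zeta>0$ are fixed, and $X$ is a fixed function with $0\le X\le\En$ and $\limsup_{t\to\infty}\E X(\cS_t)\le\ell$.
\item[(c)] $\int_{\cS_t\cap g^{-1}(K)}|\nabla g|^2\le\Lambda|K|$. Here $K\subset\overline B_{0.91}$ is a fixed compact set of positive area.
\end{enumerate}
\end{lem}

\begin{proof}
For small $\beta$, (a) follows from hypothesis~\ref{hyp-mesh}.

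For (b), let $M=r_t^{-a/2}$. By hypothesis~\ref{hyp-moment}, $\E(X(z,r_t)-M)_+\le C(1+t)^pM^{1-p}$, which is exponentially small. Let $x$ be the mean function of $X\wedge M$. By \eqref{eq-two}, the integral of $X\wedge M$ over $U$ differs from $\int_Ux(\tau_t(z,r_t))\,dz$ by at most $CM(r_t^a+e^{-ct})$ in $L^2$. This is exponentially small if $\beta$ is small. Finally, $x$ is bounded, and for large $t$ it is at most $\ell+\zeta/10$ on $[t/2,\infty)$. Now use \eqref{eq-level} and Markov's inequality.

For (c), choose a neighborhood $U\subset B_{0.92}$ of $K$ with $|U|\le2|K|$. On the event (a), a point $y\in\cS_t$ belongs to $\cS_t(z,r_t)$ whenever $|z-g(y)|<r_t/2$. For large $t$, the integral in (c) is therefore at most $\frac4\pi\int_U\En(z,r_t)\,dz$. Apply (b) with $X=\En$ and $\zeta=|K|$.
\end{proof}

\subsection{Compactness}\label{sec-compact}

\begin{lem}\label{lem-chart}
Let $\cS$ be a non-empty patch, and rescale $\Xi$ in the same way as $g$. Then
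\[
\Xi^{-1}(B_{0.89})\subset\cS\qquad\text{and}\qquad\Xi^{-1}(B_{0.79})\subset\cS^\circ\subset\Xi^{-1}(B_{0.81}).
\]
A $\frac1{100}$-chart takes each value in $B_{3/4}$ exactly once.
\end{lem}

\begin{proof}
On $\cS$ we have $|\Xi-g|\le0.002$. A boundary point of $\cS$ lies in a triangle of $\cS$ which shares a vertex with a triangle outside $\cS$. At that vertex $|g|\ge0.9$. So $\Xi(\partial\cS)$ misses $B_{0.89}$. Since $\Xi(\cS)$ meets this disk, it contains it. The inclusions follow. The last statement is the argument principle on the curve $\Xi^{-1}(\partial B_{0.78})$, outside of which the chart has modulus greater than $3/4$.
\end{proof}

\begin{lem}\label{lem-compact}
Let $D=B_{0.85}$. Consider a sequence of embedded triangulations with $\mesh(B_{0.9})\to0$, and put $\Omega_n=\Xi_n^{-1}(D)$. Suppose that for each closed dyadic square $K\subset D$,
\[
\limsup_{n\to\infty}\int_{\Omega_n\cap g_n^{-1}(K)}|\nabla g_n|^2\le\Lambda|K| .
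\]
Let $\phi_n:\Omega_n\to\C$ be injective and holomorphic, normalized so that $\psi_n=\phi_n\circ\Xi_n^{-1}$ fixes $0$ and $1/2$. Then a subsequence of $\psi_n$ converges locally uniformly to a quasiconformal embedding $\psi$, with dilatation bounded in terms of $\Lambda$. Along any such subsequence the following hold.
\begin{enumerate}
\item[(a)] If $\psi$ is conformal, then for each $\delta>0$ the patch $\cS(0,1)$ of the $n$th triangulation has a $\delta$-chart for large $n$.
\item[(b)] If there are continuous $G_n\in W^{1,2}_{\rm loc}(\Omega_n)$ with $\sup|G_n-g_n|\to0$ and $\int|\bar\partial G_n|^2\to0$, then $\psi$ is conformal.
\end{enumerate}
\end{lem}

\begin{proof}
We follow the usual normal families argument for quasiconformal maps \cite{LV}. Let $f\in C_c^\infty(D)$. Dirichlet energy is conformally invariant. So the function $f\circ g_n\circ\phi_n^{-1}$, extended by zero, has energy at most $\Lambda\int|\nabla f|^2+o(1)$. It follows that for each fixed ring domain $A\Subset D$, the capacity of $\psi_n(A)$ is at most $\Lambda$ times that of $A$, plus $o(1)$.

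Apply this to a small round annulus of large modulus around a given point. The outer complementary component of its image contains $\infty$ and one of $0,1/2$. The inner component therefore has small spherical diameter. Thus the $\psi_n$ are equicontinuous in the spherical metric. Let $\psi$ be a subsequential limit. It fixes $0$ and $1/2$, so it is not constant.

Suppose $\psi(z)=\psi(z')$ with $z\ne z'$. Choose disjoint arcs in $D$ from $z$ and from $z'$ to points where $\psi$ takes a different value. Their images under $\psi_n$ have diameters bounded below and distance tending to zero. The capacity between the images therefore tends to infinity. This contradicts the energy bound for a function $f$ equal to $1$ near one arc and $0$ near the other. So $\psi$ is injective. Like the $\psi_n$, it preserves orientation and omits $\infty$.

Now $g_n\circ\phi_n^{-1}\to\psi^{-1}$ locally uniformly on $\psi(D)$. Lower semicontinuity gives $\int_{\psi(U)}|\nabla\psi^{-1}|^2\le\Lambda|U|$ for open $U\subset D$. Differentiating this inequality of measures shows that $|\nabla\psi^{-1}|^2\le\Lambda\det\nabla\psi^{-1}$ almost everywhere. Hence $\psi^{-1}$ and $\psi$ are quasiconformal.

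For (a), use the function $\psi^{-1}\circ\phi_n$. For (b), note that $G_n\circ\phi_n^{-1}\to\psi^{-1}$ locally uniformly while its $\bar\partial$-derivative tends to zero in $L^2$. So $\psi^{-1}$ is holomorphic by Weyl's lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-general}(i)}\label{sec-flat}

For a non-empty patch and $b\in\D$, define
\[
\Def_b(\cS):=\min\Big\{\sup_{\cS^\circ}|F-(g+b\bar g)|:F\text{ holomorphic on }\cS^\circ\Big\}.
\]
The minimum exists by Montel's theorem, and it is convex and continuous in $b$. For the empty patch set $\Def_b=1$. Write $\Def=\Def_0$, so that $\Def\le1$.

\begin{lem}\label{lem-qual}
$\Def(\cS_t)\to0$ in probability as $t\to\infty$.
\end{lem}

\begin{proof}
It suffices to consider a subsequence of a given sequence $t_n\ge n$. By Lemma~\ref{lem-lln} and the Borel--Cantelli lemma, the assumptions of Lemma~\ref{lem-compact} hold a.s., in any coupling of the $\Sigma_{t_n}$. In particular the maps $\psi_n$ are tight. By the Skorokhod representation theorem we can assume that $\psi_n\to\psi$ a.s. Let $\nu=\bar\partial\psi/\partial\psi$. By Lemma~\ref{lem-compact}(a), we only need to show that $\nu=0$.

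Fix $\zeta\in(0,1)$. Let $X(\cS)$ be the centroid of $\{b\in\D:\Def_b(\cS)<\zeta\}$, or zero if this set is empty. Rotating $g$ by an angle $\vartheta$ multiplies $X$ by $e^{2i\vartheta}$. So $\E X(\cS_t)\to0$ by hypothesis~\ref{hyp-local}. For $w\in C_c(D)$ with $|w|\le1$ and fixed small $r$, the bound \eqref{eq-two} gives
\begin{equation}\label{eq-belt}
\limsup_{n\to\infty}\Big\|\int w(z)X(\cS_{t_n}(z,r))\,dz\Big\|_2\le Cr^a .
\end{equation}

At almost every $z$, the map $\psi$ is differentiable and $\partial\psi(z)\ne0$. Fix such a point, and let $o(1)$ refer to the limit $n\to\infty$ followed by $r\to0$. On $\cS_{t_n}(z,r)^\circ$, the function $F_n=(\phi_n-\psi(z))/(r\,\partial\psi(z))$ equals $g+\nu(z)\bar g+o(1)$. Hence $\Def_{\nu(z)}=o(1)$.

Conversely, suppose $\Def_b<\zeta$, with minimizer $F$. Then $F\circ F_n^{-1}$ is holomorphic on a disk about $0$ whose radius depends only on $\Lambda$. It is within $\zeta+o(1)$ of the real-linear map which sends $y+\nu(z)\bar y$ to $y+b\bar y$. The antilinear coefficient of this map is $(b-\nu(z))/(1-|\nu(z)|^2)$. Integrating around a circle shows that $|b-\nu(z)|\le C\zeta+o(1)$.

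Therefore $|X(\cS_{t_n}(z,r))-\nu(z)|\le C\zeta+o(1)$. By \eqref{eq-belt} and Fatou's lemma for bounded functions, $\E|\int w\nu|\le C\zeta$. Since $\zeta$ and $w$ are arbitrary, $\nu=0$ a.s.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}(i)]
Let $X=\Def^2\cdot\En$. By Lemma~\ref{lem-lln}(c), $\P[\En(\cS_t)>\pi\Lambda]$ is exponentially small. Together with the $L^p$ bound in hypothesis~\ref{hyp-moment} and Lemma~\ref{lem-qual}, this gives $\E X(\cS_t)\to0$. So for each fixed $k\in\mathbb N$, Lemma~\ref{lem-lln} shows that the following hold outside an event of exponentially small probability, with $r=r_t$:
\begin{itemize}
\item $r\le1/k$ and $\mesh(B_{0.95})\le10^{-3}r$;
\item the bound of Lemma~\ref{lem-lln}(c) holds for all dyadic squares in $D$ of side at least $1/k$;
\item $\int_{B_{0.9}}X(z,r)\,dz\le1/k$.
\end{itemize}
We show that these conditions imply $\Def(\cS_t)<\delta$ when $k$ is large.

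Choose a translate $\{z_j\}$ of the grid $\frac r{10}\mathbb Z^2$ for which $r^2\sum_{z_j\in B_{0.9}}X(z_j,r)\le100/k$. Let $\{\vartheta_j\}$ be a smooth partition of unity subordinate to the disks $B_{r/2}(z_j)$, with $|\nabla\vartheta_j|\le C/r$. In the original units, there are holomorphic functions $F_j$ on $\cS_t(z_j,r)^\circ$ with $|F_j-g|\le r\Def(z_j,r)$. On $\Xi^{-1}(D)$ put $G=\sum_j(\vartheta_j\circ g)F_j$. Then $|G-g|\le r$ and
\[
\bar\partial G=\sum_j(F_j-g)\,\bar\partial(\vartheta_j\circ g),\qquad\text{so}\qquad
\int|\bar\partial G|^2\le Cr^2\sum_{z_j\in B_{0.9}}X(z_j,r)\le\frac Ck .
\]
If the implication failed along a sequence $k\to\infty$, we would obtain a sequence of triangulations contradicting parts (b) and (a) of Lemma~\ref{lem-compact}.
\end{proof}

\section{Convergence of the conformal factor}\label{sec-conv}

In this section we prove Theorem~\ref{thm-general}(ii). Section~\ref{sec-twoscale} contains deterministic estimates for the average and the oscillation of the conformal factor. In Section~\ref{sec-tight} we show that the oscillation is bounded in $L^2$. In Section~\ref{sec-ident} we identify the limit.

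We use two parameters $0<\delta\le s\le1/100$, and we put $\lambda=\log(1/s)$. \emph{In this section, constants depend on $s$ or $\delta$ only if this is indicated by a subscript.}

\subsection{Comparing two scales}\label{sec-twoscale}

Fix a smooth probability density $w$ supported in $B_{1/8}$. Let $\rho$ be the density of $\sum_{j\ge0}s^j\xi_j$, where the $\xi_j$ are independent with density $w$. Then $\rho$ is supported in $B_{1/4}$, and its derivatives are bounded by those of $w$. Write $\rho_z=s^{-2}\rho((\cdot-z)/s)$. The reason for this choice is the exact identity
\begin{equation}\label{eq-refine}
\rho=\int w(z)\rho_z\,dz .
\end{equation}
For a patch $\cS$ define
\begin{align*}
\Av(\cS)&:=\sup\{(u_F,\rho):F\text{ a $\delta$-chart}\},\\
\Osc(\cS)&:=\sup\big\{|(u_F,f)|:F\text{ a $\tfrac1{100}$-chart},\ f\in C_c^\infty(B_{1/2}),\ \textstyle\int f=0,\ \|\nabla f\|_\infty\le1\big\}.
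\end{align*}
Each is set equal to zero if there is no chart of the required kind. Note that $\Osc$ does not depend on $s$ or $\delta$.

\begin{lem}\label{lem-crude}
$|\Av|+\Osc\le CZ$.
\end{lem}

\begin{proof}
Let $F$ be a $\frac1{100}$-chart and $u=u_F$. We bound $\int_{B_{1/2}}|u|$. The integral of $e^{2u}$ is at most the number of triangles, so Jensen's inequality gives $\int_{B_{1/2}}u_+\le CZ$.

For $y\in F^{-1}(B_{1/2})$, let $d(y)$ be the intrinsic distance from $y$ to the vertex set. The function $F$ is bounded by $1$ on a flat disk of radius $d(y)/4$ around $y$. Cauchy's estimate gives $u(F(y))\ge\log(d(y)/4)$. So $u$ is bounded below except on the images of the disjoint open balls of radius $1/2$ around the vertices.

Consider one such ball, around a vertex $v$, whose image meets $B_{1/2}$. Its image lies in $B_{3/4}$, so $F$ is injective on it. The ball has a holomorphic coordinate $\xi\in\D$ in which $d=\frac12|\xi|^{\deg v/6}$. The circle averages of $|F'(\xi)|^2$ increase with the radius, and $\log(1/|\xi|)$ decreases. Hence
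\[
\int_\D\log\frac1{|\xi|}\,|F'(\xi)|^2\,d\xi\le\frac12\int_\D|F'(\xi)|^2\,d\xi .
\]
The integral of the negative part of $u$ over the image of the ball is therefore at most $C\deg v$ times the area of that image. Sum over $v$.
\end{proof}

\begin{lem}\label{lem-change}
Let $F_1,F_2$ be $\delta'$-charts of a patch, with $\delta'\le1/100$. Then
\begin{equation}\label{eq-chart}
|(u_{F_1},\rho)-(u_{F_2},\rho)|\le C\delta'(1+\Osc).
\end{equation}
If $f$ is as in the definition of $\Osc$, there is $\tilde f\in C_c^\infty(B_{0.55})$ with $\int\tilde f=0$, $\|\nabla\tilde f\|_\infty\le C$, and $|(u_{F_2},f)-(u_{F_1},\tilde f)|\le C$.
\end{lem}

\begin{proof}
The map $\psi=F_2\circ F_1^{-1}$ is within $2\delta'$ of the identity on $B_{3/4}$. On $B_{0.6}$ it is univalent, $|\psi'-1|\le14\delta'$, and $|\psi''|\le C\delta'$. For $f$ supported in $B_{1/2}$, put $\tilde f=(f\circ\psi)|\psi'|^2$. Then $\int\tilde f=\int f$, and \eqref{eq-change} gives
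\[
(u_{F_2},f)=(u_{F_1}-\log|\psi'|,\tilde f).
\]
This proves the second statement. For the first, note that $\tilde\rho-\rho$ has mean zero, is supported in $B_{1/2}$, and has gradient at most $C\delta'$.
\end{proof}

\begin{lem}\label{lem-twoscale}
Suppose that $\mesh(B_{0.9})\le10^{-3}s$ and that $\cS=\cS(0,1)$ has a $\delta s$-chart $F$. Put $\mathcal O=1+\int_{B_{0.6}}\Osc(z,s)\,dz$. Then
\begin{equation}\label{eq-I}
\Big|\Av(\cS)-\lambda-\int w(z)\Av(z,s)\,dz\Big|\le C\delta(\Osc(\cS)+\mathcal O).
\end{equation}
Let $f\in C_c^\infty(B_{0.55})$ with $\int f=0$ and $\|\nabla f\|_\infty\le1$, and let $f_s(z)=(f,\rho_z)$. Then
\begin{equation}\label{eq-II}
\Big|(u_F,f)-\int f_s(z)\Av(z,s)\,dz\Big|\le Cs\,\mathcal O.
\end{equation}
Finally, for every $y\in\R$,
\begin{equation}\label{eq-III}
\Osc(\cS)\le C+C\int_{B_{0.6}}|\Av(z,s)-y|\,dz+Cs\,\mathcal O.
\end{equation}
\end{lem}

\begin{proof}
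For $z\in B_{0.6}$, the function $(F-z)/s$ is a $\delta$-chart of $\cS(z,s)$. Its conformal factor is $u_F(z+s\,\cdot)-\lambda$. By \eqref{eq-chart},
\begin{equation}\label{eq-small}
|(u_F,\rho_z)-\lambda-\Av(z,s)|\le C\delta(1+\Osc(z,s)).
\end{equation}
Also $|(u_F,\rho)-\Av(\cS)|\le C\delta(1+\Osc(\cS))$. Now \eqref{eq-I} follows from \eqref{eq-refine}.

Next, write
\[
f=\int f_s(z)\rho_z\,dz+\int(f-f_s(z))\rho_z\,dz .
\]
Only points $z\in B_{0.6}$ contribute. In the coordinates of $\cS(z,s)$, the test function $(f-f_s(z))\rho_z$ becomes $(f(z+s\,\cdot)-f_s(z))\rho$. This has mean zero and gradient at most $Cs$. Its pairing with the conformal factor is therefore at most $Cs\Osc(z,s)$. For the first integral use \eqref{eq-small}, $\delta\le s$, and $\int f_s=0$. This gives \eqref{eq-II}.

Since $\int f_s=0$, we can subtract $y$ from $\Av(z,s)$ in \eqref{eq-II}. The second statement of Lemma~\ref{lem-change}, with $F_1=F$, then gives \eqref{eq-III}.
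\end{proof}

\subsection{The oscillation is bounded}\label{sec-tight}

Define
\[
m(t):=\E\Av(\cS_t),\qquad V(t):=\|\Av(\cS_t)-m(t)\|_2,\qquad W(t):=\|\Osc(\cS_t)\|_2 .
\]
By Lemma~\ref{lem-crude} and hypothesis~\ref{hyp-moment},
\begin{equation}\label{eq-apriori}
|m(t)|+V(t)+W(t)\le C(1+t_+).
\end{equation}
The goal of this subsection is to remove the growth in $t$ for $V$ and $W$.

\begin{prop}\label{prop-tight}
The function $W$ is bounded on $\R$. There is a constant $C$ such that $\limsup_{t\to\infty}V(t)\le C$ for all choices of $s$ and $\delta$.
\end{prop}

Let $\tau$ denote a Gaussian variable with mean $t-Q\lambda$ and variance $\lambda$. Set
\begin{equation}\label{eq-e}
M(t):=m(t)-\frac tQ,\qquad e(t):=m(t)-\lambda-\E m(\tau)=M(t)-\E M(\tau).
\end{equation}
The constant $1/Q$ enters through the last equality. The next lemma shows that $e$ controls the increments of $M$, even if $e$ is not integrable.

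\begin{lem}\label{lem-renewal}
For $|b|\le1$ and $t\in\R$,
\[
|M(t+b)-M(t)|\le|e(t+b)|+|e(t)|+C_s\int_\R\frac{|e(t+x)|}{(1+|x|)^3}\,dx .
\]
\end{lem}

\begin{proof}
The operator $M\mapsto\E M(\tau)$ is a convolution with Fourier multiplier $P(\xi)=\exp(-iQ\lambda\xi-\lambda\xi^2/2)$. The only real zero of $1-P$ is at $0$, and it is simple because $Q>0$. Hence
\[
k_b(\xi):=\frac{(e^{ib\xi}-1)P(\xi)}{1-P(\xi)}
\]
is a Schwartz function, uniformly in $|b|\le1$. We have $e^{ib\xi}-1=(e^{ib\xi}-1+k_b)(1-P)$. This is an identity between convolutions with rapidly decaying measures. It can therefore be applied to $M$, which grows at most linearly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-tight}]
\emph{Step 1: three inequalities.} By hypothesis~\ref{hyp-mesh} and Theorem~\ref{thm-general}(i), the assumptions of Lemma~\ref{lem-twoscale} fail with probability exponentially small in $t$. Take $y=m(t-Q\lambda)$ in \eqref{eq-III}. By Lemma~\ref{lem-crude}, all terms in \eqref{eq-I} and \eqref{eq-III} have $L^4$ norm at most $C_s(1+t_+)$. So the contribution of the exceptional event to their $L^2$ norms tends to zero.

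Let $\kappa(t)$ denote a bounded function, depending on $s$ and $\delta$, which tends to zero as $t\to\infty$. Put
\[
\overline W(t)=1+W(t)+\|W(\tau)\|_2,\qquad J(t)=\|m(\tau)-m(t-Q\lambda)\|_2 .
\]
By \eqref{eq-one}, $\|\mathcal O\|_2\le C\overline W(t)+\kappa(t)$. We claim that for all $t\in\R$,
\begin{align}
|e(t)|&\le C\delta\overline W(t)+\kappa(t),\label{eq-a}\\
V(t)&\le Cs^a\|V(\tau)\|_2+J(t)+C\delta\overline W(t)+\kappa(t),\label{eq-b}\\
W(t)&\le C+C\|V(\tau)\|_2+CJ(t)+Cs\overline W(t)+\kappa(t).\label{eq-c}
\end{align}
On any half-line $(-\infty,t_0]$ these follow from \eqref{eq-apriori}, after enlarging $\kappa$. For large $t$, Lemma~\ref{lem-avg} applies with $r=s$. To get \eqref{eq-a}, take expectations in \eqref{eq-I} and use \eqref{eq-one}. To get \eqref{eq-b}, bound $V(t)$ by $\|\Av(\cS_t)-\lambda-m(t-Q\lambda)\|_2$ and use \eqref{eq-I} and \eqref{eq-two}. To get \eqref{eq-c}, take $L^2$ norms in \eqref{eq-III} and use \eqref{eq-one}.

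\emph{Step 2: closing the inequalities.} For $\alpha\in(0,1]$, let $[f]=\sup_t|f(t)|/(1+\alpha t_+)$. By \eqref{eq-apriori}, the quantities $[e],[V],[W]$ are finite. No constant below depends on $\alpha$.

The variable $(\tau-t)_+$ is dominated by the supremum of a Brownian motion with drift $-Q$. Hence $\|f(\tau)\|_2\le C[f](1+\alpha t_+)$, with $C$ independent of $s$. Summing Lemma~\ref{lem-renewal} over unit steps gives, for all real $b$,
\begin{equation}\label{eq-incr}
|M(t+b)-M(t)|\le C_s[e](1+\alpha t_+)(1+|b|)^2 .
\end{equation}
Thus $[J]\le C_s(1+[e])$. By \eqref{eq-a}, $[J]\le C_s\delta[W]+C_{s,\delta}$. Substituting into \eqref{eq-b} and \eqref{eq-c}, we obtain
\begin{align*}
[V]&\le Cs^a[V]+C_s\delta[W]+C_{s,\delta},\\
[W]&\le C[V]+(Cs+C_s\delta)[W]+C_{s,\delta}.
\end{align*}
Choose $s=s_0$ so that $Cs^a$ and $Cs$ are at most $1/4$. Then choose $\delta=\delta_0$ small enough in terms of $s_0$. The terms containing $[V]$ and $[W]$ on the right can now be absorbed, so $[V]+[W]\le C_{s_0,\delta_0}$. Letting $\alpha\to0$ shows that $W$ is bounded, and that $V$ is bounded for the parameters $(s_0,\delta_0)$.

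\emph{Step 3: other parameters.} Let $\Av_0$ and $\rho^0$ correspond to $(s_0,\delta_0)$. The function $\rho-\rho^0$ has mean zero and gradient at most $C$. By \eqref{eq-chart}, $|\Av-\Av_0|\le C(1+\Osc)$ whenever the patch has a $\min(\delta,\delta_0)$-chart. As in Step 1, the complementary event contributes $o(1)$ in $L^2$. Hence $\limsup_{t\to\infty}V(t)\le C$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-general}(ii)}\label{sec-ident}

By Proposition~\ref{prop-tight} and \eqref{eq-a}, the function $e$ is bounded and $\limsup_{t\to\infty}|e(t)|\le C\delta$. Lemma~\ref{lem-renewal} and dominated convergence give
\begin{equation}\label{eq-Mflat}
\limsup_{t\to\infty}\|M(\tau)-M(t-Q\lambda)\|_2\le C_s\delta .
\end{equation}

Fix $f$ as in the theorem. With probability tending to one, Lemma~\ref{lem-twoscale} applies with $F=F_t$. On this event, \eqref{eq-II} shows that $(u_{F_t},f)$ differs from $\int f_s(z)\Av(z,s)\,dz$ by at most $Cs\,\mathcal O$. By \eqref{eq-two} and Proposition~\ref{prop-tight},
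\[
\limsup_{t\to\infty}\Big\|\int f_s(z)\big(\Av(z,s)-m(\tau_t(z,s))\big)\,dz\Big\|_2\le Cs^a .
\]
Since $\int f_s=0$,
\[
\int f_s(z)m(\tau_t(z,s))\,dz=\frac1Q\int f_s(z)h_s(z)\,dz+\int f_s(z)\big(M(\tau_t(z,s))-M(t-Q\lambda)\big)\,dz .
\]
The last term is controlled by \eqref{eq-Mflat}. So, outside an event whose probability tends to zero, $(u_{F_t},f)$ differs from $Q^{-1}\int f_sh_s$ by a variable of $L^2$ norm at most $Cs+Cs^a+C_s\delta+o(1)$. Moreover $\int f_sh_s\to(h,f)$ in $L^2$ as $s\to0$. Send $t\to\infty$, then $\delta\to0$, then $s\to0$. We conclude that $(u_{F_t},f)\to(h,f)/Q$ in probability.

The set of test functions in the theorem is totally bounded for the norm $\|\nabla f\|_\infty$. The field $h$ is a.s.\ a bounded functional for this norm. With probability tending to one, the norm of $u_{F_t}$ on mean-zero test functions is at most $\Osc(\cS_t)$, which is tight. So the convergence is uniform in $f$.\qed

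\section{Application to mated-CRT maps}\label{sec-mated}

We first recall the results about LQG and SLE which we use, and show that the mated-CRT map is an embedded triangulation. We then check the hypotheses of Section~\ref{sec-general} in a disk away from the origin. Finally we pass from such disks to the whole plane.

\subsection{The embedding by cells}\label{sec-facts}

\begin{enumerate}
\item[(F1)] \textbf{Quantum cone} \cite[Section 4.3]{DMS}. The restriction of $\hc+\gamma\log|\cdot|$ to $\D$ has the law of the field $h$ of Section~\ref{sec-general}. Given $\hc$ outside $\D$, it is a zero-boundary GFF plus a harmonic function. There are random radii $r_b$, tending to infinity with $b$, such that $\hc(r_b\,\cdot)+Q\log r_b-b$ has the law of $\hc$.

\item[(F2)] \textbf{Space-filling SLE} \cite{IG4}. The curve $\eta$ is continuous and proper. Modulo parameterization, its law is invariant under complex affine maps. A fixed point is a.s.\ hit once. Each segment is the closure of its interior, and segments traced during non-overlapping time intervals have disjoint interiors.

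The curve is a function of a whole-plane GFF $\hIG$ modulo $2\pi\chi$, where $\chi=2/\gamma-\gamma/2$. The left and right boundaries of its segments consist of flow lines of $\hIG$, and these are locally determined by the field. If $U\Subset U'$ are open, then $\hIG|_{U'}$ determines the excursions of $\eta$ in $U$, modulo parameterization \cite[Section 2]{GMS-harm}.

\item[(F3)] \textbf{Mating of trees} \cite{DMS}; see also \cite{GMS-tutte}. The relation $\eta(t)=\eta(t')$ is the equivalence relation generated by the pairs with $L_t=L_{t'}=\inf_{[t,t']}L$ and the analogous pairs for $R$. Two non-consecutive intervals are joined by an $L$-edge exactly when the left boundaries of their cells share a non-trivial arc, and similarly for $R$. The cyclic order of the edges at a vertex is the order of these arcs along the boundary of its cell. The pair $(\hc,\eta(\cdot+1))$ has the law of $(\hc,\eta)$ after a random complex affine change of coordinates.

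\item[(F4)] \textbf{Segments contain disks} \cite[Proposition 3.4 and Remark 3.9]{GHM}. Fix $d,q>0$. With probability $1-O(\varrho^q)$ as $\varrho\to0$, every segment of $\eta$ in $\D$ of diameter at least $d$ contains a disk of radius $\varrho$.

\item[(F5)] \textbf{The LQG measure} \cite{DS,RV}. Let $h$ be as in Section~\ref{sec-general}. Then $\E\mu_h(dz)=dz$, and $\mu_h(\D)$ has moments of all orders in $(0,4/\gamma^2)$. For each $q>0$ there is $C_q$ such that $\E\mu_h(B_\varrho(z))^{-q}\le C_q\varrho^{-C_q}$ for all disks in $\D$. Under the measure $\mu_h(dz)\,d\P$, the field given $z$ has the law of $h-\gamma\log|\cdot-z|$.
\end{enumerate}

Let $g$ send each vertex $I$ of $\Sigma^\ep$ to $\eta(\min I)$, and extend $g$ affinely to the triangles. Let $H_T$ be the union of the three cells of $T$.

\begin{lem}\label{lem-embed}
For almost every $(\hc,\eta)$ and every $\ep>0$, these data a.s.\ form an embedded triangulation.
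\end{lem}

\begin{proof}
Only the homeomorphism $\Xi$ needs an argument. We use the usual topological picture of the mating. Define $\Pi:\R^2\to\C$ by $\Pi(t,y)=\eta(t)$ when $-e^{-R_t}\le y\le e^{-L_t}$. Any other point lies on a horizontal segment outside this region whose endpoints are on one of the two bounding graphs. By (F3), $\Pi$ has the same value at the two endpoints, and we give it this value on the segment. Then $\Pi$ is continuous, proper and onto, and its fibers are connected. Such a map of the plane can be approximated by homeomorphisms within any prescribed positive continuous error \cite{You,Sie}.

Draw each vertex $I$ at the midpoint of $I\times\{0\}$, and draw the edges between consecutive intervals along the axis. Almost surely the infima of $L$ over the intervals are distinct. So for each $L$-edge $\{I,J\}$ there is a horizontal segment above the graph of $e^{-L}$ joining the parts of the graph over $I$ and over $J$. These segments can be chosen disjoint. Extend them to the vertices by disjoint arcs under those parts of the graph. Treat the $R$-edges in the same way. This identifies $\Sigma^\ep$ with $\R^2$ so that $\Pi(\partial T)\subset H_T$ for each triangle $T$.

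Choose a homeomorphism $\Xi$ within $\frac12\diam H_T$ of $\Pi$ on each $T$. It preserves orientation, since $L$ corresponds to the left side of $\eta$. The Jordan domain $\Xi(T)$ lies within $\frac12\diam H_T$ of the convex hull of $H_T$, and this hull contains $g(T)$.
\end{proof}

\subsection{Checking the hypotheses}\label{sec-check}

Fix a disk $B_{r_0}(z_0)\Subset\D\setminus\{0\}$. Let $f_0\in C_c^\infty(\D\setminus\{0\})$ equal $\gamma\log|\cdot|$ on this disk, and let $h'=\hc+f_0$. By (F1) and the Cameron--Martin theorem, the laws of $h'$ and $\hc$ are equivalent. Condition on $h'_{r_0}(z_0)$ and put
\[
h:=h'(z_0+r_0\,\cdot)-h'_{r_0}(z_0).
\]
Apply the same affine map to $\eta$ and $\hIG$. Then $(h|_\D,\hIG)$ has the law required in Section~\ref{sec-general}. Also, given its values outside $\D$, the field $h$ is a zero-boundary GFF plus a harmonic function in $\D$.

Parameterize $\eta$ by $\mu_{h+t}$, cut it at the times in $\cT^1$, and let $\Sigma_t$ be the resulting embedded triangulation. In the regular case each cell has mass one. In the Poisson case the endpoints of the cells form a Poisson process of intensity $\mu_{h+t}$, given the fields.

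\begin{prop}\label{prop-hyp}
The family $\Sigma_t$ satisfies hypotheses~\ref{hyp-local}--\ref{hyp-moment}.
\end{prop}

We prove this in three lemmas. When we consider a disk $B_r(z)\subset\D$, we rescale it to $\D$ and condition on its level $\tau$. By \eqref{eq-zoom}, the LQG measure on $\D$ is then distributed as $e^{\gamma\tau}\mu_h$ and is independent of $\eta$ modulo parameterization. We call this measure $\mu$. Let $n$ be $\mu(\D)$ in the regular case, and the number of Poisson points in $\D$ in the Poisson case.

At most $n$ cells lie in $\D$. Each vertex is the middle vertex, in time order, of exactly one triangle on each side of the real line. So at most $2n$ triangles have $H_T\subset\D$.

\begin{lem}\label{lem-energy}
Hypothesis~\ref{hyp-mesh} and the two energy bounds in hypothesis~\ref{hyp-moment} hold.
\end{lem}

\begin{proof}
Let $E$ be the event that some segment of $\eta$ in $\D$ of diameter at least $1/8$ has mass at most one (regular case), or has no Poisson point in its interior (Poisson case). We first show that for each $q>0$,
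\begin{equation}\label{eq-E}
\P[E\mid\tau]\le C_qe^{-q\tau_+}.
\end{equation}
Let $\tau$ be large and $\varrho=e^{-\beta\tau}$. By (F4), outside an event of probability $O(e^{-q\tau})$, each segment of diameter at least $1/8$ contains one of $O(\varrho^{-2})$ fixed disks of radius $\varrho$. Apply (F5) with a high negative moment and then take $\beta$ small. With the same probability, all of these disks have mass at least $e^{\gamma\tau/2}$. In the Poisson case they then all contain Poisson points, up to a smaller error. This proves \eqref{eq-E}.

For hypothesis~\ref{hyp-mesh}, let $r=e^{-\beta t}$ with $\beta$ small. If a cell of diameter at least $r$ meets $B_{0.96}$, then $E$ occurs for one of $O(r^{-2})$ fixed disks of radius $r$. By \eqref{eq-E} and \eqref{eq-zoom}, this has exponentially small probability. The three cells of a triangle meet pairwise, so the hypothesis follows.

For the energy, fix $1<p<4/\gamma^2$ and put $N=2n1_E$. This bounds the number of triangles with $H_T\subset\D$ and $\diam H_T\ge1/4$. Given $\tau$, we have
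\[
\|N\|_p\le Ce^{-c|\tau|}.
\]
For $\tau\le0$ this follows from (F5). For $\tau\ge0$ it follows from (F5), \eqref{eq-E} and H\"older's inequality.

Let $N(z,r)$ be the corresponding variable for a subdisk. The energy of $g$ on $T$ is at most $C(\diam H_T)^2$. Choose $k$ with $2\diam H_T\le2^{-k}<4\diam H_T$. Then $T$ is among the triangles bounded by $N(z,2^{-k})$ for all $z$ in a disk of radius $2^{-k-1}$. Hence
\[
\En\le C\sum_{k\ge7}\int_{B_{0.91}}N(z,2^{-k})\,dz .
\]
For fixed $z$, the levels $\tau_k$ of the disks $B_{2^{-k}}(z)$ form a Gaussian random walk with negative drift started from $\tau$. Its expected number of visits to a unit interval is uniformly bounded. So $\E[\En]\le C\sum_k\E e^{-c|\tau_k|}\le C$. Also $\|\En\|_p\le C\sum_k\|e^{-c|\tau_k|}\|_p\le C(1+\tau_+)$, because the summands decay exponentially for $k\ge C\tau_+$.
\end{proof}

\begin{lem}
The bound on $Z$ in hypothesis~\ref{hyp-moment} holds.
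\end{lem}

\begin{proof}
Since $\E n=\pi e^{\gamma\tau}$, we have $\|\log(2+2n)\|_4\le C(1+\tau_+)$. It remains to show that the maximal degree in the definition of $Z$ exceeds $k$ with probability at most $Ce^{\gamma\tau-ck}$.

First consider the quantum cone. Cut $\eta$ either at the integers, or at the points of $\{0\}\cup\cT^1$ with $\cT^1$ Poisson. We claim that the degree of the interval $I$ starting at $0$ has an exponential tail. Start $L$ at the right endpoint of $I$. The later $L$-neighbors of $I$ are intervals in which it attains a new minimum, up to the time it passes $\inf_IL$. The distance it must descend has an exponential tail. From a stopping time at which $L$ is at its running minimum, it has a fixed positive chance of descending by $1$ before two more cuts occur. The strong Markov property gives an exponential tail for the number of these neighbors. The earlier neighbors and the $R$-neighbors are treated in the same way. By Brownian scaling, the claim is unaffected by adding a constant to the field.

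Now return to the patch, which we can assume is non-empty. A vertex counted in $Z$ has its cell in $B_{0.86}$. This cell and its neighbors lie in $B_{0.01}(z)$ for any point $z$ of the cell. Under $\mu(dz)\,d\P$ and given $z$, rescale $B_{0.01}(z)$ to $\D$. By (F5) and (F1), the field there is a quantum cone restricted to $\D$, plus an independent constant.

In the Poisson case, apply the Mecke formula to the starting points of the cells. Together with the claim, it bounds the expected number of counted vertices of degree greater than $k$ by $Ce^{\gamma\tau-ck}$.

In the regular case, this number is the $\mu$-measure of the union of the corresponding cells. The positions of the cuts are not determined by the field near $z$, so we use a bound which holds for all positions. In the cone, let $I$ be any unit interval containing $0$. Consider any family of non-overlapping unit intervals whose cells share boundary arcs with $\eta(I)$. Each of them overlaps an integer interval which is equal or adjacent to $[-1,0]$ or $[0,1]$. Each integer interval overlaps at most two of them. So the size of the family is at most $2(2+\deg[-1,0]+\deg[0,1])$, which has an exponential tail. Integrating over $z$ again gives the bound $Ce^{\gamma\tau-ck}$.
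\end{proof}

\begin{lem}
Hypothesis~\ref{hyp-local} holds.
\end{lem}

\begin{proof}
Rescale a disk to $\D$. By (F2) and (F3), the cells contained in $B_{0.92}$, with their left and right boundaries, determine the oriented complex formed by the triangles among them. The patch is non-empty exactly when $B_{0.9}$ is covered by cells whose vertices are completely surrounded by triangles of this complex with $\diam H_T\le10^{-3}$. So these cells determine the patch.

In the Poisson case, the patch is therefore a function of $\hIG|_\D$ and the Poisson points in $\D$. The hypothesis holds with no error term. Rotation invariance follows from (F2).

In the regular case, consider the excursions of $\eta$ in $B_{0.95}$ which hit $\overline B_{0.92}$. The \emph{core} of such an excursion is the part between its first and last visits to $\overline B_{0.92}$. Its \emph{phase} is the starting time of the core modulo $1$. The patch is determined by $\hIG|_\D$, the restriction of $\mu$ to the cores, and the phases. Define $\cK$ by taking the phases to be independent and uniform. The laws $\mathbf P_\tau$ are again rotation invariant. We must show that the true phases are almost independent and uniform. We use the standard device of resampling the GFF along bump functions.

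Condition on $\hIG$ and on the levels. In a disk of large level $\tau$, let $\varrho=e^{-\beta\tau}$. By (F4), outside an event of probability $O(e^{-\tau})$, the part of each excursion before its core contains an open disk $D_j$ of radius $\varrho$. These disks are disjoint from each other and from the cores, and there are at most $\varrho^{-2}$ of them. Fix a non-negative smooth bump function in $\D$ of unit Dirichlet norm which is positive on $\overline B_{1/2}$. Let $f_j$ be its translate and dilate supported in $D_j$.

Do this in each of the one or two given disks. By the Markov property, the field equals $\hat h+\sum_ja_jf_j$, where the $a_j$ are independent standard Gaussians, independent of $\hat h$. The measure on the cores does not depend on the $a_j$. List all the cores in chronological order. The time from the start of core $j-1$ to the start of core $j$ is a function of $\hat h$ plus $y_j(a_j)$, where
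\[
y_j(x)=\int_{D_j}e^{\gamma xf_j}\,d\mu_{\hat h}.
\]
The phase of the first core is uniform and independent of these times, because of the shift $\theta$. It therefore suffices to bound the sum over $j$ of the total variation distances of $y_j(a_j)$ modulo $1$ from the uniform law.

Let $D_j'$ be the disk concentric with $D_j$ of half the radius. We have $0\le y_j''\le Cy_j'$ and $y_j'(x)\ge ce^{-C|x|}\mu_{\hat h}(D_j')$. For any variable with a density, the distance of its fractional part from uniform is at most the total variation of that density. With $\varphi$ the standard Gaussian density, the latter quantity is here
\[
\int_\R\Big|\frac d{dx}\frac{\varphi(x)}{y_j'(x)}\Big|\,dx\le\frac C{\mu_{\hat h}(D_j')}\le\frac{Ce^{C|a_j|}}{\mu(D_j')} .
\]
By (F5) and Cauchy--Schwarz, the expected sum of these terms over the cores in a disk of level $\tau$ is at most $C\varrho^{-C}e^{-\gamma\tau}$. Take $\beta$ small and average over the levels.
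\end{proof}

This completes the proof of Proposition~\ref{prop-hyp}.

\subsection{Proof of Theorem~\ref{thm-main}}

\emph{Step 1: charts near every point.} Call a possibly random disk $B_r(z)$ \emph{good} if there are holomorphic functions $F^\ep$ on the subsets $\cS(z,r)^\circ$ of $\Sigma^\ep$ such that the following hold in probability as $\ep\to0$, in the original units:
\begin{itemize}
\item $\mesh(B_{0.9r}(z))\to0$ and $\sup|F^\ep-g|\to0$;
\item $(u_{F^\ep}-\hc/Q,f)\to0$ uniformly over $C^2$-bounded sets of mean-zero $f\in C_c^\infty(B_{r/2}(z))$.
\end{itemize}
This notion is unchanged by affine changes of coordinates and by adding a constant to the field.

The map with parameter $\ep$ built from $h'$ is, up to rescaling, $\Sigma_t$ with $t=h'_{r_0}(z_0)+Q\log r_0+\gamma^{-1}\log(1/\ep)$. By Proposition~\ref{prop-hyp}, Theorem~\ref{thm-general} and absolute continuity, each fixed disk $B_{r_0}(z_0)\Subset\D\setminus\{0\}$ is good. By the scaling property in (F1), there are countably many good disks whose concentric half-size disks cover $\C\setminus\{0\}$. By the last statement of (F3) and the stationarity of $\cT^\ep$, the same is true of $\C\setminus\{\eta(1)\}$. Since $\eta(1)\ne0$, we obtain good disks $B_{r_j}(z_j)$ such that the disks $B_{r_j/2}(z_j)$ cover $\C$.

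Given a sequence of values of $\ep$ tending to zero, pass to a subsequence along which the convergences above hold a.s.\ for every $j$. Write $F_j^\ep$ for the charts. The rest of the argument is deterministic.

\emph{Step 2: the uniformizing map.} The maps $\psi_j^\ep=\phi^\ep\circ(F_j^\ep)^{-1}$ are univalent on $B_{3r_j/4}(z_j)$. We claim that they converge locally uniformly to the identity.

Temporarily compose $\phi^\ep$ with an affine map so that $\psi_1^\ep$ fixes $z_1$ and has derivative $1$ there. The transition maps $F_k^\ep\circ(F_j^\ep)^{-1}$ tend to the identity. Apply the Koebe distortion theorem along chains of overlapping disks. Every subsequence then has a further subsequence along which each $\psi_j^\ep$ converges to a univalent function. The limits agree on overlaps, so they define an entire function. It is injective by Hurwitz's theorem, since $\phi^\ep$ is injective. So it is affine, and the normalization makes it the identity.

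In particular, the images of the two marked vertices tend to $0$ and $1$. The temporary affine maps therefore tend to the identity, which proves the claim. It also follows that $\phi^\ep(\Sigma^\ep)$ eventually contains any given compact set.

\emph{Step 3: the conformal factor.} Let $f\in C_c^\infty(B_{r_j/2}(z_j))$ have mean zero. By \eqref{eq-change},
\[
(u^\ep,f)=\big(u_{F_j^\ep}-\log|(\psi_j^\ep)'|,\ (f\circ\psi_j^\ep)\,|(\psi_j^\ep)'|^2\big).
\]
The test function on the right has mean zero and tends to $f$ in $C^2$, and $\log|(\psi_j^\ep)'|\to0$. Hence $(u^\ep,f)\to(\hc,f)/Q$.

Since $\C$ is connected, every mean-zero function in $C_c^\infty(\C)$ is a finite sum of mean-zero smooth functions, each supported in one of the disks $B_{r_j/2}(z_j)$. This proves \eqref{eq-main-u}. Applying it to $\Delta f$ and using \eqref{eq-curv} gives \eqref{eq-main-K}.\qed

\end{document}
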